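\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dlog}{\operatorname{dlog}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\SS}{{\mathcal S}}
\newcommand{\cA}{{\mathcal A}}
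\newcommand{\BB}{{\mathcal B}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\sub}{\subset}
\newcommand{\wt}{\widetilde}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\title[$L^p$-property for stacks of bundles]{$L^p$-property for stacks of quasiparabolic bundles over local non-archimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

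\begin{abstract}
We study Schwartz densities on the stack of quasiparabolic $G$-bundles on a curve of genus $g$ with $N$ marked points over a non-archimedean local field, where $2g-2+N>0$ and the Killing form of $G$ is nondegenerate. We prove that Schwartz half-densities are of class $L^p$ on the semistable locus for $2\le p<2g+N$, and for all finite $p\ge2$ if $N$ is large in terms of $G$. For $\PGL_2$-bundles on $\P^1$ this improves the $L^2$ theorem of Kazhdan and Polishchuk to every finite exponent. We also determine for which $p$ all Schwartz $1/p$-densities are of class $L^p$, and we disprove the conjecture that very good stacks are $L^2$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a non-archimedean local field $K$, a split connected semisimple group $G$, and a smooth projective geometrically connected curve $C$ of genus $g$ over $K$ with distinct $K$-points $c_1,\ldots,c_N$. We assume that
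$$e:=2g-2+N>0.$$
Let $\Bun$ be the stack of $G$-bundles on $C$ with Borel reductions at the points $c_i$, and let $\om$ be its canonical bundle. The Schwartz spaces of $\kappa$-densities $\SS(\Bun(K),|\om|^\kappa)$ are defined in \cite{GK}, \cite{BK}. For $\kappa=1/2$ this space carries the Hecke operators of the analytic Langlands correspondence. Integrating $\varphi\in\SS(\Bun(K),|\om|^\kappa)$ over orbits in a quotient presentation, one gets a $\kappa$-density $I\varphi$ at those points of $\Bun(K)$ where the integral converges.

Kazhdan and Polishchuk proved that $I\varphi$ is square-integrable if $\Re(\kappa)=1/2$, $G=\PGL_2$, $C=\P^1$ and $\operatorname{char}K\neq2$ (see \cite[Thm.\ A]{KP}). Their argument rests on the boundedness of Hecke operators, established in \cite{EFK}. An extension to $\PGL_2$-bundles in any genus (for $C(K)\ne\emptyset$, and in characteristic zero if $N=0$) is announced in \cite{P}. For general $G$ and $N=0$, square-integrability is a part of \cite[Conj.\ 3.5]{BK}. In this paper we treat all $G$ and all curves, and we go beyond the exponent $2$ in two ways.

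To integrate the $p$-th power of a half-density one needs a reference measure. It is supplied by the {\it theta functions}, which are sections of negative powers of $\om$ (see Sec.\ \ref{theta-sec}). One can choose finitely many theta functions $s_i\in H^0(\Bun,\om^{-k})$ with no common zero on the semistable locus. Then $\mu=(\max_i|s_i|)^{-1/k}$ is a continuous positive density on this locus.

For simple $G$, let $n_G$ be the dual Coxeter number multiplied by the ratio of the squared lengths of long and short roots. Thus $n_{\PGL_n}=n$. In general, let $n_G$ be the maximum of these numbers over the simple factors.

\bigskip

\noindent
{\bf Theorem A}. {\it Let $\varphi\in\SS(\Bun(K),|\om|^\kappa)$ with $\Re(\kappa)=1/2$, and let $p\ge2$ be a real number such that $(p-2)(1-N/n_G)<e$. Then for every theta function $s\in H^0(\Bun,\om^{-k})$,
$$\int_{\Bun}|I\varphi|^p\,|s|^{\frac{p-2}{2k}}<\infty.$$
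Hence $|I\varphi|/\mu^{1/2}\in L^p(\mu)$. In particular, this holds for $2\le p<2g+N$ for every $G$, and for all finite $p\ge2$ if $N\ge n_G$.}

\bigskip

In the setting of \cite[Thm.\ A]{KP} we have $N\ge3>n_G$, so $L^2$ gets replaced by $L^p$ with any finite $p\ge2$. One cannot take $p=\infty$ there in general (see Example \ref{unbounded-ex}).

For $\Re(\kappa)=1/p$ the density $|I\varphi|^p$ can be integrated without any choices. This leads to the notion of an {\it $L^p$-stack} (see Sec.\ \ref{def-sec}), which for $p=2$ is the one introduced in \cite{KP}. For $P\in\Bun$, let $\EE_P\sub\ad P$ be the sheaf of infinitesimal automorphisms preserving the Borel reductions. For an integer $m\ge1$, let $\Bun^{\le m}$ be the locus of $P$ such that $h^0(\FF)\le m\cdot\rk\FF$ for all subsheaves $\FF\sub\EE_P$. These are open substacks exhausting $\Bun$.

\bigskip

\noindent
{\bf Theorem B}. {\it (i) The stack $\Bun^{\le m}$ is $L^p$ for $1\le p<2+e/m$.

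\noindent
(ii) Assume that $G$ is adjoint and has a nonzero minuscule coweight, and that $C$ has a line bundle with $h^0=m$ and $h^1=0$. Then $\Bun^{\le m}$ is not $L^p$ for $p\ge2+e/m$.

\noindent
(iii) For every $G$, the stack $\Bun$ is $L^p$ if and only if $1\le p\le2$.}

\bigskip

In particular, $\Bun$ is always an $L^2$-stack. For $\PGL_2$-bundles on $\P^1$, part (ii) applies to all $m$, so the critical exponent of $\Bun^{\le m}$ is exactly $2+(N-2)/m$. In terms of $\kappa$, the bound in (i) reads $\Re(\kappa)>m/(2m+e)$. In rank $2$ the same number appears in \cite[Lem.\ A.3]{KP}, in a condition on characters of automorphism groups. Its special case $1/3$ appears in \cite[Sec.\ 2]{BK}, for the stack $[(\P^1)^3/\PGL_2]$. We do not know the optimal exponent in Theorem A when $N<n_G$, nor in Theorem B(i) when (ii) does not apply.

It was conjectured in \cite[Conj.\ B]{KP} that every very good stack is $L^2$. This is false, but it becomes true if one takes jets into account.

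\bigskip

\noindent
{\bf Theorem C}. {\it (i) For every $p>1$ there is a very good stack $[\A^4/\G_a]$ which is not $L^p$.

\noindent
(ii) Let $\operatorname{char}K=0$, and let $H=\GL_r$ act on a smooth geometrically irreducible variety $X$. If the jet stacks $[J_nX/J_nH]$ are very good for all $n\ge0$, then $[X/H]$ is $L^p$ for some $p>2$, and hence it is $L^2$.}

\bigskip

The proofs of Theorems A and B use neither Hecke operators nor resolution of singularities. In Section \ref{stacks-sec} we reduce convergence to inequalities, one set for each valuation on the variety of isomorphisms between two bundles. In Section \ref{bun-sec} we deduce these inequalities from the Riemann--Roch formula over the valuation ring and from two isotropy statements. Both statements follow from the fact that the Polyakov--Wiegmann cocycle \cite{PW} is trivial modulo logarithmic forms (Appendix \ref{cocycle-sec}). This fact is a version of the classical relation between $K_2$ and differential forms (cf.\ \cite{Bloch}). The idea of measuring a form at an arbitrary valuation against logarithmic differentials is that of Temkin's K\"ahler seminorm \cite{Temkin}.

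\bigskip

\noindent
{\it Convention}. Throughout, including in Theorems A and B, the Killing form on $\fg=\operatorname{Lie}G$ is assumed to be nondegenerate. This is automatic in characteristic zero, and for $\PGL_2$ it means that $\operatorname{char}K\ne2$. It implies that $\ell:=\operatorname{char}K$ is zero or very good for $G$. The sign $\lesssim$ denotes an inequality up to a constant factor.

\section{$L^p$-stacks}\label{stacks-sec}

\subsection{Integration}

For a tuple $u=(u_1,\ldots,u_n)$ of nonzero rational functions we write
$$du=du_1\wedge\ldots\wedge du_n,\qquad \dlog u=\frac{du}{u_1\cdots u_n},\qquad \|u\|=\max_i\max(|u_i|,|u_i|^{-1}).$$

\begin{lemma}\label{bezout-lem}
(i) Let $f:Y\to X$ be a smooth morphism of varieties of relative dimension $n$, and let $u$ be an $n$-tuple of regular functions on $Y$. Then
$$\int_{f^{-1}(x)(K)}\psi(u)\,|du|\lesssim\int_{K^n}\psi,$$
uniformly in $x\in X(K)$ and in $\psi\ge0$. In particular, if the $u_i$ are invertible and $\de>0$, the integrals of $\|u\|^{-\de}|\dlog u|$ over the fibers are uniformly bounded.

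\noindent
(ii) Let $Y$ be a smooth irreducible affine variety, $\al$ a regular top form, and $u$ a tuple of nonzero rational functions. Set $|y|=\max(1,|y_1|,\ldots,|y_r|)$, where the $y_i$ generate $K[Y]$. Then $\int_{Y(K)}\|u\|^{\de}|y|^{-M}|\al|<\infty$ for some $\de,M>0$.
\end{lemma}

\begin{proof}
(i) The morphism $(f,u):Y\to X\times\A^n$ is \'etale wherever $du$ is nonzero along the fibers of $f$. On this open set its fibers have bounded cardinality, so we can use the change of variables formula.

(ii) There is a nonzero $f\in K[Y]$ with $\|u\|\lesssim|y|^{M_1}|f|^{-1}$. Also $|\al|\lesssim|y|^{M_2}\sum_J|dy_J|$, where $y_J$ runs over the subtuples of length $n=\dim Y$. If $dy_J\neq0$, then $f$ is algebraic over $K(y_J)$, so it divides $Q(y_J)$ in $K[Y]$ for some nonzero polynomial $Q$. By (i), it remains to check that $\int_{K^n}|Q(z)|^{-\de}(1+\max|z_i|)^{-M}|dz|$ is finite for $\de\deg Q<1$ and large $M$. After a linear substitution and rescaling, $Q$ is monic in $z_1$. Factor it over $\overline K$, and note that $|z_1-a|\ge|z_1-a'|$ if $a'$ is a point of $K$ nearest to $a$. By H\"older's inequality, $\int|Q|^{-\de}(1+|z_1|)^{-2}|dz_1|$ is then bounded uniformly in $z_2,\ldots,z_n$.
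\end{proof}

More general results in the direction of (ii) can be found in \cite{GH}.

\begin{lemma}\label{holder-lem}
Let $(H,dh)$ be a $\sigma$-finite measure space, and let $W_1,W_2\ge0$ be functions on $H\times H$ with $\int W_1(h,h')dh\le1$ for all $h'$ and $\int W_2(h,h')dh'\le1$ for all $h$. Then for $f\ge0$ and $p\ge2$,
$$\Bigl(\int f\,dh\Bigr)^p\le\iint\bigl(f(h)f(h')\bigr)^{p/2}(W_1W_2)^{1-p/2}\,dh\,dh'.$$
\end{lemma}

\begin{proof}
By truncation we can assume that $0<\int f<\infty$. Let $\Psi$ be the integrand on the right, which we can assume to be integrable. Put $a=\frac1{p-1}$ and $b=\frac{p-2}{2(p-1)}$. Then $a+2b=1$ and, almost everywhere,
$$f(h)f(h')=\Psi^a\cdot(W_1f(h'))^b\cdot(W_2f(h))^b.$$
H\"older's inequality gives $(\int f)^2\le(\iint\Psi)^a(\int f)^{2b}$, and $2-2b=ap$.
\end{proof}

\subsection{Definition of the $L^p$-norm}\label{def-sec}

In the rest of this section $\XX=[X/H]$, where $X$ is a smooth variety and $H$ is $\GL_r$ or $\G_a$. We assume that the stabilizers are finite and reduced on a dense open subset of $X$. We fix a basis of $\fh=\operatorname{Lie}H$, and we write $dh$ for the dual invariant top form and for the corresponding Haar measure. Let $\Xi$ be the wedge product of the vector fields on $X$ given by this basis. It is generically nonzero.

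Elements of $\SS(\XX(K),|\om|^\kappa)$ are represented by sections $\varphi\in\SS(X(K),|\om_X|^\kappa)$. For a measurable $\kappa$-density $\varphi$ on $X(K)$ we set
$$I\varphi=\int_{H(K)}h^*\varphi\,dh.$$
For real $\kappa$ and $\varphi\ge0$ we allow the value $+\infty$. In general $|I\varphi|\le I|\varphi|$, so it will be enough to consider nonnegative $\varphi$.

There is a function $\chi\ge0$ on $X(K)$ with $I\chi=1$ almost everywhere. Indeed, on each component of $X$ choose a tuple $u$ with $\dlog u(\Xi)\ne0$, and put $f=\|u\|^{-1}|\dlog u(\Xi)|$. By Lemma \ref{bezout-lem}(i), $If$ is bounded, and we can take $\chi=f/If$. For an invariant density $\Psi\ge0$ on $X(K)$ we set $\int_\XX\Psi=\int_{X(K)}\chi\Psi$. Since $H(K)$ is unimodular, Fubini's theorem gives
\begin{equation}\label{unfold-eq}
\int_\XX I\rho=\int_{X(K)}\rho\cdot I\chi=\int_{X(K)}\rho
\end{equation}
for every density $\rho\ge0$. Applying this to $\rho=\chi'\Psi$, where $\chi'$ is another such function, we see that $\int_\XX$ does not depend on $\chi$. If $\XX$ has a dense open subscheme $U$, then $\int_\XX$ is the integral over $U(K)$.

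\begin{definition}
For $p\ge1$ and a $1/p$-density $\varphi\ge0$ on $X(K)$, set $\|\varphi\|_p=(\int_\XX(I\varphi)^p)^{1/p}$. We call $\XX$ an {\it $L^p$-stack} if $\|\varphi\|_p<\infty$ for all nonnegative $\varphi\in\SS(X(K),|\om_X|^{1/p})$. A stack of infinite type is $L^p$ if all its open substacks of finite type are.
\end{definition}

Our results on $\Bun$, both positive and negative, will be proved for every presentation with $H=\GL_r$. Clearly $\|\cdot\|_p$ is monotone and subadditive. By \eqref{unfold-eq},
\begin{equation}\label{norm-eq}
\|\varphi\|_p^p=\int_{X(K)}\varphi\cdot(I\varphi)^{p-1}.
\end{equation}
For $p=2$ this is the norm of \cite{KP} (see \cite[Lem.\ 2.9]{KP}).

Every $\XX$ is $L^1$, and an $L^p$-stack is $L^{p'}$ for $1\le p'\le p$. Indeed, if $1/p'=(1-t)+t/p$ and $\rho\ge0$ is a Schwartz density, then two applications of H\"older's inequality give $\|\rho^{1/p'}\|_{p'}\le\|\rho\|_1^{1-t}\|\rho^{1/p}\|_p^t$.

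\subsection{A valuative criterion}\label{crit-sec}

Let $X_0\sub X$ be an irreducible affine open subset with a nowhere vanishing top form $\om_0$. Consider the smooth irreducible affine variety
$$Y=\{(x,h)\in X_0\times H\mid hx\in X_0\},\qquad\pi_1(x,h)=x,\quad\pi_2(x,h)=hx,$$
and the nowhere vanishing top forms $\al_i=\pi_i^*\om_0\wedge dh$ on it. The group $H$ acts on $X\times H$ in two ways, sending $(x,h)$ to $(h'x,hh'^{-1})$ and to $(x,h'h)$. These actions identify $\ker d\pi_2$ and $\ker d\pi_1$ with $\fh\ot\OO_Y$. Let $\Xi_1\in\det(\ker d\pi_2)$ and $\Xi_2\in\det(\ker d\pi_1)$ be the resulting generators.

Let $v$ be a valuation of $K(Y)$, of any rank, with valuation ring $R_v\supset K$ and value group $\Gamma_v$. A {\it logarithmic lattice} is an $R_v$-submodule $\Om'\sub\Om_{K(Y)/K}$ of full rank, generated by finitely many forms $\dlog u_i$. Let $\Theta$ be the dual lattice of derivations, and set
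$$\fa_1=\Theta\cap\ker d\pi_2,\qquad\fa_2=\Theta\cap\ker d\pi_1.$$
Choosing generators $\tau\in\det\Theta$ and $\tau_i\in\det\fa_i$, we define elements of $\Gamma_v$ by
$$a=v\bigl(\al_1(\tau)\al_2(\tau)\bigr),\qquad j_i=v(\Xi_i/\tau_i).$$

\begin{prop}\label{crit-prop}
Fix rational numbers $e>0$ and $m,A\ge0$, an integer $k\ge1$, nonzero generators $y_1,\ldots,y_n$ of $K[Y]$, and a nonzero $s_0\in K[X_0]$. Put $S=\pi_1^*s_0\cdot\pi_2^*s_0$. Assume that for every valuation $v$ of $K(Y)$ which is nonnegative on $K[X_0\times X_0]$, there exist a logarithmic lattice and an element $\la\ge0$ of $\Gamma_v\ot{\mathbb Q}$ such that
\begin{equation}\label{crit-eq}
a\ge e\la,\qquad j_1+j_2\le m\la+\frac{v(S)}{2k},\qquad v(y_i)\ge-A\la\ \text{ for all }i.
\end{equation}
Then for every compact $Z\sub X_0(K)$ and every $p\ge2$ with $(p-2)m<e$, the $1/p$-density $\varphi=1_Z\,|s_0|^{\frac{p-2}{2kp}}|\om_0|^{1/p}$ satisfies $\|\varphi\|_p<\infty$.
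\end{prop}

\begin{proof}
Choose rational numbers $t_1>p-2$ and $\eps>0$ with $t_1m+\eps A\le e$. Let $Y_Z\sub Y(K)$ be the preimage of $Z\times Z$.

{\bf Step 1}. Fix $t\in\{0,t_1\}$ and $z\in\{1,y_1,\ldots,y_n\}$. Since $R_v$ is a valuation ring, there are subtuples $u^0,u^1,u^2$ of $(u_i)$ such that $\dlog u^0$ generates $\det\Om'$ and $v(\dlog u^i(\Xi_i))=j_i$ for $i=1,2$. Here we use that the restriction of $\Om'$ to $\fa_i$ is the dual lattice of $\fa_i$. A suitable positive power of the expression
$$\frac{\al_1\al_2}{(\dlog u^0)^2}\cdot\Bigl(\frac{S^{1/2k}}{\dlog u^1(\Xi_1)\cdot\dlog u^2(\Xi_2)}\Bigr)^t\cdot z^\eps$$
is a rational function $f_v$, and $v(f_v)\ge0$ by \eqref{crit-eq}.

Consider the subring of $K(Y)$ generated by the image of $K[X_0\times X_0]$ and by all the $f_v^{-1}$. The $f_v^{-1}$ generate the unit ideal in it. Otherwise some valuation $v'$ would be nonnegative on this ring and positive on all the $f_v^{-1}$, contradicting $v'(f_{v'})\ge0$. So $1$ is a polynomial without constant term in finitely many $f_v^{-1}$, with coefficients bounded on $Y_Z$. Hence the minimum of these finitely many $|f_v|$ is bounded almost everywhere on $Y_Z$.

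Let $u$ be the tuple of all the functions $u_i$ involved, for all choices of $t$ and $z$. Set
$$w=\sum_J|\dlog u_J|,\qquad w_i=\sum_J|\dlog u_J(\Xi_i)|,\qquad\Phi=\frac{|S|^{1/2k}}{w_1w_2},$$
where the sums are over subtuples of length $\dim Y$ and $\dim H$, respectively. We have shown that almost everywhere on $Y_Z$,
\begin{equation}\label{pointwise-eq}
|\al_1\al_2|^{1/2}\,\Phi^{t/2}\,|y|^{\eps/2}\lesssim w
\end{equation}
for $t=0$ and $t=t_1$. Taking geometric means, we get this for all $t\in[0,t_1]$.

{\bf Step 2}. By \eqref{pointwise-eq} and Lemma \ref{bezout-lem}, and since $\al_2/\al_1$ is a regular function, the densities
$$|\al_1\al_2|^{1/2}\Phi^{t/2}|y|^{\eps/2}\|u\|^{-\de}\qquad\text{and}\qquad|\al_1\al_2|^{1/2}|y|^{-M}\|u\|^{\de_0}$$
are integrable on $Y_Z$, for all $\de>0$ and for some $\de_0,M>0$. Choose $\vartheta>0$ so small that $t:=(p-2)/(1-\vartheta)\le t_1$ and $M\vartheta\le(1-\vartheta)\eps/2$, and then choose $\de<\vartheta\de_0$. H\"older's inequality with the weights $1-\vartheta$ and $\vartheta$ shows that
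\begin{equation}\label{finite-eq}
\int_{Y_Z}|\al_1\al_2|^{1/2}\,\Phi^{(p-2)/2}\,\|u\|^{\de_1}<\infty\quad\text{for some }\de_1>0.
\end{equation}

{\bf Step 3}. Put $W_i=w_i\|u\|^{-\de_1/p}$ where all the entries of $u$ are invertible, and $W_i=0$ elsewhere on $(X\times H)(K)$. By Lemma \ref{bezout-lem}(i), the Haar integrals of $W_1$ over the fibers of $\pi_2$, and of $W_2$ over the fibers of $\pi_1$, are uniformly bounded. For each $x\in X(K)$, apply Lemma \ref{holder-lem} to $h\mapsto(h^*\varphi)(x)$ and to constant multiples of $W_i(hx,h'h^{-1})$. We get $(I\varphi)^p\lesssim I\rho$, where
$$\rho(x)=\int_{H(K)}(\varphi\cdot h^*\varphi)^{p/2}(x)\cdot(W_1W_2)^{1-p/2}(x,h)\,dh.$$
By \eqref{unfold-eq}, $\|\varphi\|_p^p\lesssim\int_{X(K)}\rho$, and the last integral is at most \eqref{finite-eq}.
\end{proof}

\subsection{A necessary condition}

The next lemma is a local version of the computation in \cite[Prop.\ 2.17]{KP}. We write $O$ for the ring of integers of $K$, and $q$ for the order of its residue field.

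\begin{lemma}\label{weight-lem}
Let $H=\GL_r$, and let $\nu:\G_m\to H$ be a nontrivial cocharacter fixing $x\in X(K)$. Let $d_n=\dim(T_xX)_n-\dim\fh_n$, where the subscript denotes the $\nu$-weight. If $\XX$ is $L^p$ for some $p\ge2$, then
$$\sum_{n>0}n\,d_n+(p-1)\sum_{n>0}n\,d_{-n}>0.$$
\end{lemma}

\begin{proof}
Let $\Sigma$ be the left-hand side, and let $\kappa=1/p$. We can assume that $\nu$ is diagonal. Choose nonnegative $H(O)$-invariant Schwartz sections $\varphi$ of $|\om_X|^\kappa$ and $\varphi'$ of $|\om_X|^{1-\kappa}$, both positive at $x$. Since $1/(1-\kappa)\le p$, H\"older's inequality gives
\begin{equation}\label{pairing-eq}
\int_{H(K)}\int_{X(K)}\varphi'\cdot h^*\varphi\,dh=\int_\XX I\varphi\cdot I\varphi'<\infty.
\end{equation}

By Sumihiro's theorem, $x$ has a $\nu$-invariant affine neighborhood. It has an equivariant map to $T_xX$, \'etale at $x$ and sending $x$ to $0$. Let $\psi$ be the local analytic inverse of this map, and let $h_0$ be the value of $\nu$ at a uniformizer. For a small graded lattice $\Lambda\sub T_xX$, we have $\psi(h_0w)=h_0\psi(w)$ whenever $w,h_0w\in\Lambda$. If $w$ and $h_0^iw$ lie in $\Lambda$, then so do the intermediate points, so $\psi(h_0^iw)=h_0^i\psi(w)$. Hence, for $i\ge0$,
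$$\int\varphi'\cdot(h_0^i)^*\varphi\gtrsim|\det(h_0^i|T_xX)|^\kappa\operatorname{vol}(\Lambda\cap h_0^{-i}\Lambda)\gtrsim q^{-i\sum_{n>0}n(\kappa\dim(T_xX)_n+(1-\kappa)\dim(T_xX)_{-n})}.$$
The double cosets $H(O)h_0^iH(O)$ are disjoint and have volume $\gtrsim q^{i\sum_{n>0}n\dim\fh_n}$. Since $\dim\fh_n=\dim\fh_{-n}$, we get from \eqref{pairing-eq} that $\sum_iq^{-i\Sigma/p}<\infty$.
\end{proof}

\subsection{Very good property}

A smooth irreducible stack is {\it very good} if for each $n>0$ the points with $n$-dimensional automorphism group form a locus of codimension $>n$.

\begin{proof}[Proof of Theorem C]
(i) Let $t\in\G_a$ act on $\A^4$ by
$$(x_1,x_2,x_3,x_4)\mapsto(x_1,x_2,x_3+tx_1^n,x_4+tx_2^n).$$
The stabilizer is $\G_a$ on the plane $x_1=x_2=0$, which has codimension $2$, and is trivial elsewhere. So the quotient stack is very good. For $\varphi=1_{O^4}|dx|^{1/p}$ we have $I\varphi=\max(|x_1|,|x_2|)^{-n}|dx|^{1/p}$ on $O^4$. By \eqref{norm-eq},
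$$\|\varphi\|_p^p=\int_{O^2}\max(|x_1|,|x_2|)^{-n(p-1)}|dx_1dx_2|,$$
which is infinite as soon as $n(p-1)\ge2$. For $p=2$ one can take $n=2$.

(ii) Let $\II$ be the ideal generated by the coefficients of $\Xi$. Take $X_0$, $\om_0$, $Z$ as in Sec.\ \ref{crit-sec}, and let $\varphi=1_Z|\om_0|^{1/p}$. Choose generators $z_i$ of $K[X_0]$. Then the functions $dz_J(\Xi)$ generate $\II$ on $X_0$. Put $w=1_Z\sum_J|dz_J(\Xi)|$. By Lemma \ref{bezout-lem}(i), $Iw$ is bounded. By H\"older's inequality, $(I\varphi)^p\le I(\varphi^pw^{1-p})(Iw)^{p-1}$. Hence
\begin{equation}\label{fitting-eq}
\|\varphi\|_p^p\lesssim\int_Zw^{1-p}|\om_0|.
\end{equation}

Let $n>0$, and consider an $n$-jet along which $\II$ has order exactly $n$. The Smith normal form of $\fh\ot\OO_X\to T_X$ along this jet shows that its stabilizer in $J_nH$ has dimension $n$. Therefore, the locus $\operatorname{Cont}^n(\II)$ of such jets has codimension $>n$. Now take a log resolution of $\II$, and let $r_i$ and $k_i$ be the multiplicities of its boundary components in $\II$ and in the relative canonical divisor. By the formula for the codimension of contact loci \cite[Cor.\ B]{ELM}, $\operatorname{codim}\operatorname{Cont}^{r_i}(\II)\le k_i+1$ whenever $r_i>0$. Thus $k_i+1>r_i$ for all $i$. Choose $p>2$ with $k_i+1>(p-1)r_i$ for all $i$. Computing the right-hand side of \eqref{fitting-eq} on the resolution, we see that it is finite.
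\end{proof}

\section{Quasiparabolic $G$-bundles}\label{bun-sec}

\subsection{Automorphisms}

Fix a split maximal torus and a Borel subgroup $T\sub B=TU$, and put $D=c_1+\ldots+c_N$. Let $\EE_P^0\sub\EE_P$ be the sheaf of sections with nilpotent values at the points $c_i$. Then $\EE_P/\EE_P^0=\ft^N$, and the Killing form $(\cdot,\cdot)$ gives a perfect pairing
\begin{equation}\label{duality-eq}
\EE_P\ot\EE_P^0\to\OO_C(-D).
\end{equation}
The tangent complex of $\Bun$ at $P$ is $R\Gamma(C,\EE_P)[1]$, so $\om=\det R\Gamma(C,\EE_P)$.

The locus $\Bun^{\le m}$ is open. Indeed, in a family of bundles, the $d$-dimensional subspaces $V\sub H^0(\EE_P)$ form a proper scheme over the base, and the condition that $V$ generates a sheaf of rank $<d/m$ is closed.

\begin{lemma}\label{generic-lem}
One has $H^0(C,\EE_P)=0$ on a dense open substack of $\Bun$. For such $P$, the group $\Aut(P)$ is finite \'etale, of order invertible in $K$.
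\end{lemma}

\begin{proof}
We work over an algebraically closed field. The passage to the adjoint group is an \'etale map of stacks, so for the first assertion we can assume that $G$ is adjoint. Then the differentials of the simple roots have no common kernel in $\ft$. The components of $\Bun$ are indexed by $\pi_1(G)$, and we need one suitable $P$ in each. For a $T$-bundle, let $L_\al$ be the line bundle attached to a root $\al$.

Let $g\ge2$. Each component contains $T$-bundles with $\deg L_\al\in\{0,-1\}$ for all $\al>0$. For a general one, $H^0(L_\al)=0$ for all roots and $H^1(L_\al)\ne0$ for $\al>0$. Lift it to a $B$-bundle $P$ whose classes in $H^1(L_\al)$ are nonzero for all simple $\al$. Then $H^0(\ad P)$ embeds into the kernel of the boundary map $\ft\to\bigoplus_{\al\text{ simple}}H^1(L_\al)$, which is zero.

Let $g\le1$, so that $N\ge1$. The normalizer of the Iwahori subgroup in the loop group at $c_1$ acts on $\Bun$ and permutes its components transitively. So it is enough to treat the neutral component. For $g=1$ take a general $T$-bundle of degree $0$. For $g=0$ take the trivial bundle with the reductions $B$ and $B^-$ at $c_2$ and $c_3$. In both cases the infinitesimal automorphisms form $\ft$. At $c_1$ take the reduction $uB^-u^{-1}$, with $u\in U$ regular. Its Lie algebra meets $\ft$ trivially.

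If $H^0(\EE_P)=0$, then the affine group $\Aut(P)$ is finite \'etale. In very good characteristic $\ell$ there is a $G$-equivariant isomorphism from the unipotent variety to the nilpotent cone (see \cite[Sec.\ 9.3]{BR}). It takes $U$ to $\operatorname{Lie}U$, since these are the loci contracted to the base point by a regular dominant cocharacter. So an automorphism of order $\ell$ would give a nonzero section of $\EE_P$.
\end{proof}

Thus, Section \ref{stacks-sec} applies to the open substacks of finite type in $\Bun$.

\subsection{Theta functions}\label{theta-sec}

Let $\zeta$ be the rational coweight defined by
\begin{equation}\label{zeta-eq}
\sum_{\al>0}(2\al(\zeta)-1)\,\al=0.
\end{equation}
For simple $G$, under the usual normalization of the invariant form, $\zeta$ is the half-sum of the positive roots divided by the dual Coxeter number. Hence
\begin{equation}\label{alcove-eq}
1/n_G\le\al(\zeta)\le1-1/n_G\quad\text{for all }\al>0,
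\end{equation}
and the lower bound is attained. Let $b$ be the discriminant of the Killing form on the cocharacter lattice of $T$. Then $b$ is invertible in $K$, $b\zeta$ is a cocharacter, and $\de:=b/n_G$ is an integer with $2\de\le b$.

Extracting a $b$-th root of a nonconstant rational function whose divisor is \'etale and contains $D$, we get a smooth geometrically connected cover $f:\wt C\to C$ of degree $b$ with $f^*D=b\wt D$. Let $\wt\EE_P$ be the orthogonal bundle on $\wt C$ which equals $f^*\ad P$ away from $\wt D$ and is given near $\wt D$ by
$$\Ad(z^{-b\zeta})(\fg\ot\OO_{\wt C})=\Bigl(\ft\oplus\bigoplus_\al z^{-b\al(\zeta)}\fg_\al\Bigr)\ot\OO_{\wt C}.$$
Here $z$ is a local equation of $\wt D$, and we use a trivialization of $P$ compatible with the Borel reduction. By \eqref{alcove-eq}, this lattice is preserved by the Iwahori subgroup, so it is well defined, and
\begin{equation}\label{inclusion-eq}
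f^*\EE_P\sub\wt\EE_P,\qquad(f^*\EE_P^0)(\de\wt D)\sub\wt\EE_P.
\end{equation}

Let $W\ne0$ be a vector bundle on $\wt C$ with $\chi(W)=0$, and let $k=b\cdot\rk W$. The sum of the $T$-weights of $\wt\EE_P/f^*\EE_P$ over $c_i$ is $b$ times the left-hand side of \eqref{zeta-eq}, so it is zero. Also, $\det\EE_P$ is pulled back from $C$. Therefore,
$$\det R\Gamma(\wt C,\wt\EE_P\ot W)\simeq\det R\Gamma(C,\EE_P\ot f_*W)\simeq\om^k.$$
Locally on $\Bun$, the complex $R\Gamma(\wt\EE_P\ot W)$ is given by a square matrix. Its determinant $s_W\in H^0(\Bun,\om^{-k})$ is the {\it theta function} of $W$.

By the semistable locus we mean the locus where $\wt\EE_P$ is semistable. In characteristic zero this is parabolic semistability for the weight $\zeta$. For $\PGL_2$ it is semistability for the weights $(0,1/2)$ used in \cite{KP}. By Faltings' criterion (see \cite{Fal}, \cite{Ses}), a vector bundle $V$ on a curve over an algebraically closed field is semistable if and only if $H^*(V\ot W)=0$ for some $W\neq0$. Applying this to the sum of the Galois conjugates of $\wt\EE_P$, and pushing $W$ forward from a finite extension of $K$, we see that the theta functions have no common zero on the semistable locus. Since this locus is quasi-compact and $s_{W\oplus W'}=s_Ws_{W'}$, we obtain the density $\mu$ of the introduction. Semistability plays no other role below.

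\begin{example}\label{unbounded-ex}
Let $G=\PGL_2$, $C=\P^1$, and let $N$ be even. Take the trivial bundle with one line at half of the points $c_i$ and another line at the remaining ones. It is semistable, and its automorphism group is $\G_m$. Let $\varphi\ge0$ be a Schwartz half-density supported in the semistable locus and positive at this point. The function $I\varphi/\mu^{1/2}=I(\varphi/\mu^{1/2})$ is infinite at this point, and it is lower semicontinuous by Fatou's lemma. So it is not in $L^\infty(\mu)$.
\end{example}

\subsection{Two bundles over a valuation ring}\label{pair-sec}

Let $R\supset K$ be a strictly henselian valuation ring with fraction field $F$ and valuation $v$. Let $\eta$ be the generic point of the special fiber of $C_R$. Given a closed point $x\in C_R$, we denote by $\OO$ the strict henselization of $\OO_{C_R,x}$, by $E$ its fraction field, and by $\OO_\eta$ its localization at the point over $\eta$. We put $\OO_F=\OO\ot_RF$, and we let $y$ be a local equation of $D$ on $C$ (a unit if $x\notin D_R$). Stalks at $x$ and at $\eta$ are taken over $\OO$ and $\OO_\eta$.

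A {\it torsion sheaf} is a coherent sheaf $\FF$ on $C_R$ killed by a nonzero element of $R$. It has invariants $h^i(\FF)$, $\chi(\FF)$, $r(\FF)=\len\FF_\eta$ and $\deg\FF=\chi(\FF)+(g-1)r(\FF)$, with values in the value group. Their properties are collected in Appendix \ref{val-sec}.

Let $P_1,P_2\in\Bun(R)$ be two bundles identified over $F$. Put $\EE_i=\EE_{P_i}$ and $\EE_i^0=\EE^0_{P_i}$. These are subsheaves of $\EE=\EE_i\ot F$ and $\EE^0=\EE_i^0\ot F$. Set
$$\BB=\EE_1+\EE_2,\qquad\BB^0=\EE_1^0+\EE_2^0.$$
For $t,t'\in\BB_\eta$ write $t=t_1+t_2$ with $t_i\in\EE_{i,\eta}$, and define
$$\lan t,t'\ran=(t_1,t')\in E/\OO_\eta.$$
Since the lattices $\EE_{i,\eta}$ are self-dual, this is well defined, and it is a perfect pairing between $(\BB/\EE_2)_\eta$ and $(\BB/\EE_1)_\eta$. We put
$$\la=r(\BB/\EE_1)=r(\BB/\EE_2).$$

\begin{definition}
A coherent sheaf $\II$ with $\BB\sub\II\sub\EE$ is {\it isotropic} if
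\begin{itemize}
\item[(I1)] $\II_\eta=\BB_\eta$;
\item[(I2)] the image of $\II$ in $\EE/\EE^0=\ft_F^N$ is $\ft_R^N$;
\item[(I3)] $\lan t,t'\ran\in y\OO_F+\OO_\eta$ for every closed point $x$ and all $t,t'\in\II_x$.
\end{itemize}
\end{definition}

By (I2), we have $(t,t')\in y\OO_F+R$ for $t,t'\in\II_x$. It follows that, given (I1) and (I2), the condition (I3) is automatic if $t$ or $t'$ lies in $\BB_x$.

\begin{prop}\label{isotropic-prop}
If $\II$ is isotropic, then $\chi(\II/\EE_1)+\chi(\II/\EE_2)\le-e\la$.
\end{prop}

\begin{proof}
The sheaf $\NN=\EE_1^0\cap\EE_2^0$ is the kernel of a surjection from $\EE_1^0\oplus\EE_2^0$ to the $R$-flat coherent sheaf $\BB^0$. So it is flat with torsion-free special fiber, and hence it is a vector bundle. Let $\BB^+=\NN^\vee(-D)\sub\EE$ be its dual with respect to \eqref{duality-eq}. Then $\BB^+_\eta=\BB_\eta$. By Lemma \ref{local-lem}(ii), every $\II$ satisfying (I1) lies in $\BB^+$. The sheaf $\BB^+/\BB$ vanishes at $\eta$, so its support is finite over $R$.

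Put $\II^0=\II\cap\EE^0$. By (I3) and \eqref{duality-eq}, for each closed point $x$ we have a map
$$(\II^0/\BB^0)_x\to\Hom_\OO\bigl((\BB^+/\II)_x,\ E/(y\OO_F+\OO_\eta)\bigr),\qquad t\mapsto\lan t,\cdot\ran.$$
We claim that it is injective. Suppose $(t_1,\BB_x^+)\sub y\OO_F+\OO_\eta$. Then the coordinates of $t_1$ in a basis of $\NN_x$ lie in $\OO_F+\OO_\eta$. Changing the decomposition $t=t_1+t_2$ by an element of $\NN_\eta$, we can thus assume that $t_1\in\EE^0_x$. Then also $t_2\in\EE^0_x$, so $t_i\in\EE_x^0\cap\EE_{i,\eta}=\EE^0_{i,x}$ and $t\in\BB_x^0$. This proves the claim. Using Lemma \ref{local-lem}(iv) and summing over $x$, we get
$$\chi(\II^0/\BB^0)\le\chi(\BB^+/\II).$$
By (I2), $\II/\EE_2\simeq\II^0/\EE_2^0$. Therefore,
$$\chi(\II/\EE_1)+\chi(\II/\EE_2)\le\chi(\BB^+/\EE_1)+\chi(\BB^0/\EE_2^0).$$
Finally, $\BB^0/\EE_2^0\simeq\EE_1^0/\NN$, and Lemma \ref{RR-lem}(i),(iii) gives
\[\chi(\BB^+/\EE_1)=-\chi\bigl((\EE_1^0/\NN)\ot\om_C(D)\bigr)=-\chi(\EE_1^0/\NN)-e\la.\qedhere\]
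\end{proof}

For $D=\emptyset$ this proof uses only the self-duality of $\EE_1$ and $\EE_2$. So it applies, on any curve, to any two orthogonal bundles with the same generic fiber. The conclusion then reads
\begin{equation}\label{orthogonal-eq}
\deg(\II/\EE_1)+\deg(\II/\EE_2)\le0.
\end{equation}

\subsection{The logarithmic lattice}\label{lattice-sec}

Let $[X/H]\sub\Bun$ be an open substack, with $H=\GL_r$. Take $X_0$ and $Y$ as in Sec.\ \ref{crit-sec}. Thus $Y$ is the scheme of isomorphisms between the two pull-backs of the universal bundle to $X_0\times X_0$.

Let $v$ be a valuation of $K(Y)$, nonnegative on $K[X_0\times X_0]$. Extend it to a separable closure, and let $F$ be the fixed field of the wild inertia group. The absolute Galois group of $F$ is a pro-$\ell$ group (trivial if $\ell=0$), and the valuation ring $R\sub F$ is strictly henselian. The maps $\pi_1,\pi_2$ give $P_1,P_2\in\Bun(R)$ as in Sec.\ \ref{pair-sec}. Since these maps are dominant, $H^0(\EE)=0$ by Lemma \ref{generic-lem}.

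Let $\Om=\Om_{F/K}$, and let $\Om^{\log}\sub\Om$ be the $R$-span of $\dlog K(Y)^*$. It contains $\dlog z$ for all $z\in F^*$. Indeed, the strict henselization of $R_v$ is ind-\'etale over $R_v$ and has the same value group, which gives the assertion for its fraction field. A finite tame extension of that field has a basis of radicals, of orders invertible in $K$, with valuations distinct modulo $\Gamma_v$. So $z=\sum z_i$ with $v(z_i)\ge v(z)$ and $\dlog z_i\in\Om^{\log}$, and $\dlog z=\sum(z_i/z)\dlog z_i$.

For a closed point $x\in C_R$, extend $d:F\to\Om$ to the derivation $d:E\to E\ot_F\Om$ killing $K(C)$. Then $d\OO_\eta\sub\OO_\eta\ot\Om^{\log}$. Since $E^*=F^*\OO_\eta^*$, we also have $\dlog E^*\sub\OO_\eta\ot\Om^{\log}$.

Trivialize $P_1$ and $P_2$ over $\OO$ by pulling back \'etale local trivializations on $C\times X_0$, compatible with the Borel reductions. The isomorphism $P_2\to P_1$ becomes an element $\ga\in G(\OO_F)$. Using the first trivialization, we put
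$$\theta=d\ga\cdot\ga^{-1}\in\EE_x\ot_F\Om.$$
We will need the Cartan decomposition
\begin{equation}\label{cartan-eq}
\ga=k_1tk_2,\qquad k_1,k_2\in G(\OO_\eta),\quad t\in T(E).
\end{equation}
It holds over any valuation ring containing $K$. Indeed, $\ga$ defines an $\OO_\eta$-point of the wonderful compactification of the adjoint group, and this variety is covered by the $G(K)\times G(K)$-translates of the big cell $U^-\times\A^{\rk G}\times U$ (see \cite[Sec.\ 6.1]{BrK}). Note that $\la=\sum_{\al>0}|v(\al(t))|$.

\begin{lemma}\label{theta-lem}
One has $\theta=\theta_1+\theta_2$ with $\theta_i\in\EE_{i,\eta}\ot\Om^{\log}$. Modulo $\OO_\eta\ot(\Om^{\log})^{\ot2}$, the tensor $(\theta_1,\theta)\in E\ot\Om^{\ot2}$ is congruent

\noindent
(a) to an element of $y\OO_F\ot\Om^{\ot2}$;

\noindent
(b) to a tensor vanishing on $\ker d\pi_1\times\ker d\pi_2$.
\end{lemma}

\begin{proof}
Put $\theta_1=dk_1\cdot k_1^{-1}$ and $\theta_2=\Ad(k_1t)(dt\cdot t^{-1}+dk_2\cdot k_2^{-1})$. This gives the first assertion, since $\EE_{2,\eta}=\Ad(k_1t)\fg(\OO_\eta)$.

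We view elements of $G$ as matrices via the adjoint representation, in a basis in which $T$ is diagonal and $B$ is triangular. Let $\beta$ and $c$ be as in Appendix \ref{cocycle-sec}. By Lemma \ref{beta-lem},
$$\beta(\ga)=\beta(k_1)+\beta(k_2)+c(t,k_2)+c(k_1,tk_2),$$
and the last term equals $(\theta_1,\theta_2)$. The matrices $k_i$ are products of elementary and diagonal matrices over the local ring $\OO_\eta$, so the first three terms lie in $\OO_\eta\ot(\Om^{\log})^{\ot2}$. So do $(\theta_1,\theta_1)$ and the indeterminacy $\Delta$ of $\beta$. Hence we can replace $(\theta_1,\theta)$ by any representative of $\beta(\ga)$.

(a) By Lemma \ref{local-lem}(iii), $\ga$ is a product of elementary and diagonal matrices over $\OO_F$. Formula \eqref{word-eq} gives a representative $\wt\beta\in\OO_F\ot\Om^{\ot2}$. This proves (a) if $x\notin D_R$. Otherwise $\OO_F/y=F$, and reduction modulo $y$ commutes with $d$. The reduction of $\ga$ is triangular, so by Lemma \ref{beta-lem} for the field $F$, the reduction of $\wt\beta$ lies in $(\Om^{\log})^{\ot2}$. Subtracting it from $\wt\beta$, we get (a).

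(b) The residual gerbe of $\Bun$ at the image of the generic point of $X_0$ has finite \'etale inertia of order invertible in $K$, by Lemma \ref{generic-lem}. Let $F_0$ be the separable closure in $F$ of its residue field, and let $F_i\supset F_0$ be the separable closure of $\pi_i^*K(X_0)$ in $F$. The absolute Galois groups of these three fields are quotients of that of $F$. By the Schur--Zassenhaus theorem, the gerbe has exactly one isomorphism class of objects over each of them.

So there is a bundle $P_0$ over $F_0$ with isomorphisms $P_0\simeq P_i$ over $F_i$. The given isomorphism $P_2\to P_1$ becomes an $F$-point of the \'etale group $\Aut(P_0)$. It is defined over $F_0$, so we can assume it to be the identity. Choose a basis of $\ad P_0$ over $F_0(C)$, and let $\ga_i$ be its matrix in the trivialization of $P_i$. Then $\ga=\ga_1\ga_2^{-1}$ as matrices. The entries of $\ga_i$ are separably algebraic over $F_i(C)$, so they lie in the subfield of $E$ killed by $\ker d\pi_i$. Factoring $\ga_1$ and $\ga_2^{-1}$ over these subfields, we see that each term of
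$$\beta(\ga)=\beta(\ga_1)+\beta(\ga_2^{-1})+c(\ga_1,\ga_2^{-1})$$
has a representative vanishing on $\ker d\pi_1\times\ker d\pi_2$.
\end{proof}

Choose a nonempty finite set $\Sigma$ of closed points of $C_R$, containing those on $D_R$ and those where $\BB\ne\BB^+$. For $x$ on $c_i$, the image of $\theta$ in $\ft\ot\Om$ is the logarithmic differential of the torus part of $\ga(c_i)\in B(F)$, so it lies in $\ft\ot\Om^{\log}$. This statement and Lemma \ref{theta-lem}, for all $x\in\Sigma$, involve only finitely many elements of $\Om^{\log}$. So we can choose a logarithmic lattice $\Om'$, containing $\pi_1^*\Om_{X_0}$ and $\pi_2^*\Om_{X_0}$, such that they hold with $R\ot\Om'$ in place of $\Om^{\log}$. From now on we extend the scalars in $\Theta$ and $\fa_i$ to $R$. This does not change $a$ and $j_i$.

Next we globalize $\theta$. Zariski locally on $C\times X_0$, choose connections along $X_0$ on the universal bundle, preserving the Borel reductions. Pulling them back, we get a finite open covering of $C_R$, indexed by $n$, with connections $\nabla_1^n,\nabla_2^n$ on the common generic fiber. The differences $\theta^n=\nabla_1^n-\nabla_2^n$ are local sections of $\EE\ot\Om$. A change of $n$ changes $\nabla_i^n$ by a section of $\EE_i\ot\pi_i^*\Om_{X_0}$, and modulo such sections $\theta^n$ equals $\theta$ at each $x$. Hence the coherent sheaves
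$$\II=\BB+\OO_{C_R}\cdot\theta^n(\Theta),\qquad\cA_i=\EE_i+\OO_{C_R}\cdot\theta^n(\fa_i)\sub\II$$
are well defined. For $\xi\in\fa_i$ the sections $\theta^n(\xi)$ glue to a global section of $\FF_i:=\cA_i/\EE_i$. Let $M_i\sub H^0(\FF_i)$ be the module of these sections. It generates $\FF_i$.

\begin{prop}\label{main-prop}
The sheaf $\II$ is isotropic, and
$$a\ge e\la,\qquad j_i\le\len M_i,\qquad r(\FF_1)+r(\FF_2)\le\la.$$
\end{prop}

\begin{proof}
Conditions (I1) and (I2) hold by the choice of $\Om'$. For $x\in\Sigma$, condition (I3) follows from Lemma \ref{theta-lem}(a). For other $x$ it is automatic, since then $\II_x=\BB_x$. By Lemma \ref{theta-lem}(b), the submodules $\FF_{2,\eta}\sub(\BB/\EE_2)_\eta$ and $\FF_{1,\eta}\sub(\BB/\EE_1)_\eta$ are orthogonal under a perfect pairing. This gives the last inequality.

Let $V_i$ be the free $R$-module $\pi_i^*T_X$. Since $H^0(\EE)=0$, the Kodaira--Spencer map gives an exact sequence
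$$0\to\fh_R\to V_i\to H^1(\EE_i)\to0.$$
For $\tau\in\Theta$, the vector $d\pi_i(\tau)$ lies in $V_i$, and its class is represented by the cocycle $(\nabla_i^n-\nabla_i^{n'})(\tau)$. The difference of these two cocycles is the coboundary of the cochain $(\theta^n(\tau))$ with values in $\II$. Hence
$$\Theta\sub\Lambda:=V_1\times_{H^1(\II)}V_2.$$
Here $\Lambda$ is a lattice in the tangent space of $Y$ at our $F$-point.

The map $H^1(\EE_1)\oplus H^1(\EE_2)\to H^1(\II)$ is surjective, since $\II/\BB$ has support finite over $R$. Together with the cohomology sequence of $\EE_2\sub\II$, this shows that the image of $\Lambda\to V_1$ has colength $h^1(\II/\EE_2)$, and that the kernel contains $\fh_R$ with colength $h^0(\II/\EE_2)$. The form $\al_1$ takes a unit value on a generator of $\det V_1\ot\det\fh_R$. So its value on a generator of $\det\Lambda$ has valuation $-\chi(\II/\EE_2)$. The same holds with the indices exchanged. By Proposition \ref{isotropic-prop},
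$$a\ge-\chi(\II/\EE_2)-\chi(\II/\EE_1)\ge e\la.$$

Finally, for $\xi\in\fa_i$, the boundary in $H^1(\EE_i)$ of the corresponding section of $\FF_i$ is, up to sign, the class of $d\pi_i(\xi)$. So the kernel of $\fa_i\to M_i$ is contained in $\fh_R$. Hence $j_i\le\len(\fa_i/(\fa_i\cap\fh_R))\le\len M_i$.
\end{proof}

\begin{lemma}\label{coord-lem}
There are generators $y_i$ of $K[Y]$ and an integer $A$, independent of $v$, such that $v(y_i)\ge-A\la$.
\end{lemma}

\begin{proof}
Let $V$ be a faithful representation of $G$. Since $G$ is semisimple, it is closed in $\operatorname{End}(V)$. So $Y$ is closed in the linear scheme over $X_0\times X_0$ classifying homomorphisms between the two associated vector bundles. As the $y_i$, take generators of $K[X_0\times X_0]$ and linear coordinates on this scheme. By \eqref{cartan-eq}, there is an integer $A$, depending only on the weights of $V$, such that $z\ga$ is integral at $\eta$ whenever $z\in R$ has valuation $A\la$. By Lemma \ref{local-lem}(ii), $z\ga$ then extends to a homomorphism over $C_R$. Hence $zy_i\in R$.
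\end{proof}

\subsection{The proof of the $L^p$ property}

By subadditivity of the norm, in both theorems it is enough to bound densities supported in one chart $X_0$. In view of Proposition \ref{main-prop} and Lemma \ref{coord-lem}, only the middle inequality in \eqref{crit-eq} remains to be checked.

\begin{proof}[Proof of Theorem A]
The case $p=2$ is contained in Theorem B(i), which is proved below, so let $p>2$. Write $s=s_W=s_0\om_0^{-k}$ on $X_0$. We can assume that $s_0\ne0$. Since $s$ is $H$-invariant, the integral in question is at most the $p$-th power of the norm of the $1/p$-density $|\varphi|\cdot|s|^{(p-2)/2kp}$. So it is enough to check \eqref{crit-eq} with $m=\max(0,1-N/n_G)$.

Let $\wt\EE_i=\wt\EE_{P_i}$, and let $\wt\EE$ be the common generic fiber of these bundles. Since $s_0\ne0$, we have $H^*(\wt\EE\ot W)=0$. For a coherent subsheaf $\cA\sub\wt\EE$ with $\cA\ot F=\wt\EE$, put $\sigma(\cA)=\len H^1(\cA\ot W)\ge0$. Then $\sigma(\wt\EE_1)+\sigma(\wt\EE_2)=v(S)$. By Lemma \ref{RR-lem}(i), for $\cA\sub\cA'$ we have
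\begin{equation}\label{sigma-eq}
\sigma(\cA)-\sigma(\cA')=\rk W\cdot\deg(\cA'/\cA).
\end{equation}

Put $\cA_i^0=\cA_i\cap\EE^0$. By (I2), $\cA_i^0/\EE_i^0\simeq\FF_i$. Using \eqref{inclusion-eq}, define
$$\wt\cA_i=\wt\EE_i+(f^*\cA_i^0)(\de\wt D)\sub\wt\EE.$$
By Lemma \ref{local-lem}(ii), $(f^*\EE^0)(\de\wt D)\cap\wt\EE_i=(f^*\EE_i^0)(\de\wt D)$. Hence $\wt\cA_i/\wt\EE_i\simeq(f^*\FF_i)(\de\wt D)$. By the projection formula and Lemma \ref{RR-lem}(i), this sheaf has degree $b\deg\FF_i+\de N\,r(\FF_i)$. By Lemma \ref{RR-lem}(ii) and Proposition \ref{main-prop}, $\deg\FF_i\ge j_i-r(\FF_i)$. So \eqref{sigma-eq} gives
\begin{equation}\label{gain-eq}
\sigma(\wt\EE_i)-\sigma(\wt\cA_i)\ge k\bigl(j_i-(1-N/n_G)\,r(\FF_i)\bigr).
\end{equation}

Next, regard $\wt C$ as a curve without marked points. The sheaf $\wt\cA_1+\wt\cA_2$ is isotropic with respect to $\wt\EE_1$ and $\wt\EE_2$. Indeed, (I1) is clear, and (I3) has to be checked only for two sections of $(f^*\II^0)(\de\wt D)$. For these it follows from (I3) for $\II$, because $y$ vanishes to order $b\ge2\de$ along $\wt D$. By \eqref{orthogonal-eq} and \eqref{sigma-eq}, $\sigma(\wt\cA_1+\wt\cA_2)\ge v(S)/2$. Therefore,
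$$\sigma(\wt\cA_1)+\sigma(\wt\cA_2)=\sigma(\wt\cA_1+\wt\cA_2)+\sigma(\wt\cA_1\cap\wt\cA_2)\ge v(S)/2.$$
Adding the two inequalities \eqref{gain-eq} and using Proposition \ref{main-prop}, we get
$$j_1+j_2\le\frac{v(S)}{2k}+m\bigl(r(\FF_1)+r(\FF_2)\bigr)\le\frac{v(S)}{2k}+m\la.$$
So Proposition \ref{crit-prop} applies. The assertion about $\mu$ follows from the inequality $\mu^{1-p/2}\le\sum_i|s_i|^{(p-2)/2k}$.
\end{proof}

\begin{proof}[Proof of Theorem B]
(i) We can assume that $p\ge2$. If $[X/H]\sub\Bun^{\le m}$, then the special fibers of $P_1$ and $P_2$ lie in $\Bun^{\le m}$. By Lemma \ref{sections-lem}, $\len M_i\le m\,r(\FF_i)$. Hence $j_1+j_2\le m\la$ by Proposition \ref{main-prop}, and we apply Proposition \ref{crit-prop} with $s_0=1$.

For the remaining parts, let $P$ be induced from a $T$-bundle over $K$, with the reduction $B$ at every $c_i$. Then
$$\EE_P=(\ft\ot\OO_C)\oplus\bigoplus_{\al>0}L_\al\oplus\bigoplus_{\al>0}L_\al^{-1}(-D),\qquad\chi(L_\al^{-1}(-D))=-\chi(L_\al)-e.$$
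Let $\nu\neq0$ be a dominant cocharacter of $T\sub\Aut(P)$. Suppose that an open substack $[X/\GL_r]$ containing $P$ is $L^p$, with $p\ge2$. By Hilbert's Theorem 90, $P$ comes from a point of $X(K)$. Apply Lemma \ref{weight-lem} to $\pm\nu$, with the sign for which the last summand has nonnegative weights. We obtain
\begin{equation}\label{necessary-eq}
(p-2)\sum_{\al>0}\al(\nu)\chi(L_\al)<e\sum_{\al>0}\al(\nu).
\end{equation}

(ii) Let $\nu$ be minuscule, and let $P=\nu(L)$, where $h^0(L)=m$ and $h^1(L)=0$. Then $\deg L\ge0$, so $\EE_P$ is a sum of line bundles with $h^0\le m$. A subsheaf of rank $n$ projects injectively to the sum of some $n$ of them, so $P\in\Bun^{\le m}$. Now \eqref{necessary-eq} says that $(p-2)m<e$.

(iii) By (i), $\Bun$ is $L^p$ for $1\le p\le2$. If $p>2$, then \eqref{necessary-eq} fails for $P=\nu(L)$ when $\deg L$ is large.
\end{proof}

\appendix

\section{Sheaves on a curve over a valuation ring}\label{val-sec}

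We keep the notation $R,F,x,\OO,\OO_F,\OO_\eta,E$ of Sec.\ \ref{pair-sec}, and we let $\fm\sub R$ be the maximal ideal. A finitely presented torsion $R$-module has the form $\bigoplus R/z_i$. Its length $\len=\sum v(z_i)$ is additive in exact sequences and is preserved by $\Hom_R(\cdot,F/R)$. The ring $\OO_\eta$ is ind-\'etale over a Gauss valuation ring, so it is a valuation ring with the same value group as $R$. Finitely presented algebras over a valuation ring are coherent (see \cite[Sec.\ 7.3]{Glaz}), so the coherent sheaves on $C_R$ are the finitely presented ones.

We call $f\in\OO$ {\it primitive} if its image in the discrete valuation ring $\OO/\fm\OO$ is nonzero. We denote the order of this image by $\operatorname{ord}f$.

\begin{lemma}\label{local-lem}
(i) For primitive $f$, the algebra $\OO/f$ is finite and free over $R$, and it is isomorphic to $\Hom_R(\OO/f,R)$ as an $\OO$-module.

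\noindent
(ii) $\OO_F\cap\OO_\eta=\OO$.

\noindent
(iii) The ring $\OO_F$ is Euclidean.

\noindent
(iv) If $M$ is a finitely presented $\OO$-module with $M_\eta=0$, then $M$ is finitely presented over $R$, and $\Hom_\OO(M,E/(y\OO_F+\OO_\eta))\simeq\Hom_R(M,F/R)$.
\end{lemma}

\begin{proof}
(i) On an \'etale neighborhood of $x$, the equation $f=0$ defines a scheme which is quasi-finite over $R$, and flat by the fiberwise criterion. Since $R$ is strictly henselian, $\OO/f$ is finite and free. Its special fiber is a quotient of a discrete valuation ring, hence self-dual. The last assertion follows by Nakayama's lemma.

(ii) If $f'/f\in\OO_F$, with $f'\in\OO$ and $f$ primitive, then $f'$ is an $R$-torsion element of $\OO/f$. It vanishes by (i).

(iii) By (ii), a nonzero element of $\OO_F$ has the form $zf$, with $z\in F^*$ and $f$ primitive. We assign to it the number $\operatorname{ord}f$. Lift an $R$-basis of $\OO/f$ to $\OO$. Modulo $f$, every element of $\OO_F$ is an $F$-linear combination of these lifts. A nonzero combination has the form $z'f'$, where $z'\in F^*$ and $f'\in\OO$ is nonzero in $\OO/(\fm,f)$. Thus $\operatorname{ord}f'<\operatorname{ord}f$.

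(iv) The module $M$ is killed by a primitive element $f$. Multiplication by $y$ identifies $E/(\OO_F+\OO_\eta)$ with $E/(y\OO_F+\OO_\eta)$. By (ii), the $f$-torsion of the former module is $f^{-1}\OO_F/(\OO_F+f^{-1}\OO)\simeq(\OO/f)\ot F/R$. By (i), this is $\Hom_R(\OO/f,F/R)$.
\end{proof}

\begin{lemma}\label{RR-lem}
The cohomology modules of a torsion sheaf $\FF$ on $C_R$ are finitely presented, so $h^i(\FF)=\len H^i(\FF)$ and $\chi=h^0-h^1$ are defined. Moreover:

\noindent
(i) $\chi(\FF\ot W)=\rk W\cdot\chi(\FF)+\deg W\cdot r(\FF)$ for every vector bundle $W$ on $C$.

\noindent
(ii) If $\FF$ is globally generated, then $h^0(\FF)\le\deg\FF+r(\FF)$.

\noindent
(iii) If $\cA\sub\cA'$ are vector bundles on $C_R$ with the same generic fiber, then $\chi((\cA^\vee/\cA'^\vee)\ot\om_C)=-\chi(\cA'/\cA)$.
\end{lemma}

\begin{proof}
Suppose $\FF$ is globally generated. Adding generators one at a time, we get a finite filtration with quotients $\OO_{C_R}/\II$. We have $\II_\eta=z\OO_\eta$ for some $z\in R$. By Lemma \ref{local-lem}(ii), $\II\sub z\OO_{C_R}$. So $\OO_{C_R}/\II$ is an extension of $\OO_C\ot R/z$ by a sheaf whose support is finite over $R$. For sheaves of these two kinds, and for their twists by line bundles on $C$, finite presentation and (i) are clear. Every $\FF$ becomes globally generated after such a twist, so both hold in general.

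The same filtration gives $h^1(\OO_{C_R}/\II)=g\cdot v(z)$. Hence $h^1(\FF)\le g\cdot r(\FF)$, which is (ii). Part (iii) is Serre duality for the perfect complexes $R\Gamma(\cA)$ and $R\Gamma(\cA')$.
\end{proof}

\begin{lemma}\label{sections-lem}
Let $\cA$ be a vector bundle on $C_R$ such that $h^0\le m\cdot\rk$ for all subsheaves of its special fiber. Let $M$ be a finitely generated submodule of $H^0(\cA\ot F/R)$, and let $\FF\sub\cA\ot F/R$ be the sheaf it generates. Then $\len M\le m\,r(\FF)$.
\end{lemma}

\begin{proof}
For a torsion module $Q$ and $0\neq z\in\fm$, let $Q(z)$ be the module of elements killed by $z$, modulo those killed by an element of smaller valuation. If $Q=\bigoplus R/z_i$, then $Q(z)$ is a vector space over the residue field, of dimension $\#\{i\mid v(z_i)\ge v(z)\}$. The same holds over $\OO_\eta$.

Multiplication by $z$, followed by reduction modulo $\fm$, embeds $M(z)$ into $H^0(\cA/\fm\cA)$ and $\FF_\eta(z)$ into the generic stalk of $\cA/\fm\cA$. The first image is contained in the second. So $M(z)$ generates a subsheaf of rank at most $\dim\FF_\eta(z)$, and $\dim M(z)\le m\dim\FF_\eta(z)$. Both dimensions are step functions of $v(z)$. Summing over the steps, weighted by their lengths, we get the assertion.
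\end{proof}

\section{The Polyakov--Wiegmann cocycle}\label{cocycle-sec}

Let $E$ be a field, and let $d:E\to\Om$ be a derivation with values in an $E$-vector space. Let $\Delta\sub\Om^{\ot2}$ be the additive subgroup generated by the tensors $\dlog z\ot\dlog z'$. For $\ga,\ga'\in\GL_n(E)$, where $n\ge3$, put
$$c(\ga,\ga')=\operatorname{tr}(\ga^{-1}d\ga\ot d\ga'\,\ga'^{-1})\in\Om^{\ot2}.$$
The Leibniz rule shows that $c$ is a $2$-cocycle.

\begin{lemma}\label{beta-lem}
There is a map $\beta:\GL_n(E)\to\Om^{\ot2}/\Delta$, vanishing on upper and lower triangular matrices, such that $\beta(\ga\ga')=\beta(\ga)+\beta(\ga')+c(\ga,\ga')$.
\end{lemma}

Thus, if $\ga=\ga_1\cdots\ga_r$ with elementary or diagonal factors, then $\beta(\ga)$ is represented by
\begin{equation}\label{word-eq}
\sum_{i=2}^rc(\ga_1\cdots\ga_{i-1},\ga_i).
\end{equation}

\begin{proof}
Consider the group $\GL_n(E)\times(\Om^{\ot2}/\Delta)$ with the product
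$$(\ga,\xi)(\ga',\xi')=(\ga\ga',\xi+\xi'+c(\ga,\ga')).$$
We need a splitting $\ga\mapsto(\ga,\beta(\ga))$. If $\ga$ and $\ga'$ lie in one Borel subgroup containing the diagonal torus, then $c(\ga,\ga')=\sum_i\dlog\ga_{ii}\ot\dlog\ga'_{ii}\in\Delta$. So $\ga\mapsto(\ga,0)$ is a homomorphism on each such subgroup.

We use Steinberg's presentation of $\operatorname{SL}_n(E)$ (see \cite[\S6]{St}). It implies that $\GL_n(E)$ is generated by the elementary matrices $e_{ij}(z)$ and the diagonal matrices, subject to relations of two kinds. Each relation of the first kind holds inside one of the above Borel subgroups. The relations of the second kind say that $w_{ij}(z)w_{ij}(-1)$ is the diagonal matrix with entries $z,z^{-1}$ in places $i,j$, where
$$w_{ij}(z)=e_{ij}(z)e_{ji}(-z^{-1})e_{ij}(z).$$
A direct computation gives
$$c\bigl(e_{ij}(z),e_{ji}(-z^{-1})\bigr)=\dlog z\ot\dlog z,\qquad c\bigl(e_{ij}(z)e_{ji}(-z^{-1}),e_{ij}(z)\bigr)=0.$$
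The factors of $w_{ij}(-1)$ are killed by $d$, so they contribute nothing. Hence the lifts $(\ga,0)$ of the generators satisfy all the relations, and they define the required splitting.
\end{proof}

\end{document}
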